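\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\1}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{The Fourier multiplier problem for multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which multiplicative functions are Fourier multipliers of $L^p(\T)$, apart from those whose mean square decays like a power. For $1<p<\infty$ and $p\ne2$, such a function $f$ is a multiplier if and only if
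\[
 \sum_{\ell\text{ prime}}\ \sup_{k\ge1}\bigl|f(\ell^k)-\chi(\ell^k)\ell^{ikt}\bigr|<\infty
\]
for some Dirichlet character $\chi$ and some real $t$. Thus the completely multiplicative $\pm1$ multipliers are exactly the modified characters, and neither the squarefree numbers nor the sums of two squares span a complemented subspace of $L^p(\T)$.

Along the way we solve, with the same exclusion, the inverse problem for the $L^p$ means of exponential sums with $1$-bounded multiplicative coefficients, for every $1<p<2$. The mean is $O(x^{1-1/p})$ if and only if, for some $\chi$ and $t$,
\[
 \sum_{\ell\text{ prime}}\ \sum_{k\ge1}\frac{|f(\ell^k)-\chi(\ell^k)\ell^{ikt}|^p}{\ell^{k(p-1)}}<\infty.
\]
\end{abstract}

\maketitle

\section{Introduction}

We put $\T=\R/\Z$ and $e(u)=e^{2\pi iu}$. The letter $\ell$ always stands for a prime, while $p$ is reserved for Lebesgue exponents. A sequence $m:\Z\to\C$ is a \emph{multiplier of $L^p(\T)$} if there is a constant $C$ such that
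\begin{equation}\label{eq:mult}
 \Bigl\|\sum_n m(n)c_ne(n\alpha)\Bigr\|_p\le C\Bigl\|\sum_nc_ne(n\alpha)\Bigr\|_p
\end{equation}
for all finitely supported $(c_n)$. For $p=2$ the multipliers are the bounded sequences, and for $p=1$ they are the Fourier coefficients of measures. Describing them for $1<p<\infty$, $p\ne2$, is an old open problem. It is open even when $m$ is the indicator function of a set $A$. In that case \eqref{eq:mult} says that the closed span $L^p_A$ of $\{e(n\alpha):n\in A\}$ is complemented in $L^p(\T)$; see Rudin \cite{Rudin} and Rosenthal \cite{Rosenthal}. Necessary and sufficient conditions have been found only within special classes of symbols, as in the work of Heo, Nazarov and Seeger \cite{HNS} on radial multipliers of $\R^d$.

We study the problem for multiplicative functions $f:\N\to\C$, extended by zero to $\Z$. Write $S_f(x,\alpha)=\sum_{n\le x}f(n)e(n\alpha)$. Testing \eqref{eq:mult} on the Dirichlet kernel gives the necessary condition
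\begin{equation}\label{eq:test}
 \mathcal N_{f,p}(x):=\Bigl(\int_0^1|S_f(x,\alpha)|^p\,d\alpha\Bigr)^{1/p}\ll x^{1-1/p}\qquad(x\ge1).
\end{equation}
If $1<p<2$ and $\sum_{n\le x}|f(n)|^2\gg x$, the Hausdorff--Young inequality shows that this is the smallest order $\mathcal N_{f,p}$ can have. So we meet a second question: which multiplicative functions are extremal in this sense?

For the M\"obius and Liouville functions, \eqref{eq:test} fails for every $p<2$, by Davenport's estimate and H\"older's inequality. The $k$-free numbers behave differently. Following work of Br\"udern, Granville, Perelli, Vaughan and Wooley \cite{BGPVW} and of Balog and Ruzsa \cite{BR}, Keil \cite{Keil} showed that their indicator function satisfies \eqref{eq:test} precisely when $p>1+1/k$. In particular, this test and its dual leave open whether the squarefree numbers give a multiplier for $3/2<p<3$.

The earlier results for general multiplicative $f$ concern the $L^1$ mean. Pandey and Radziwi\l\l{} \cite{PR} proved that a small $L^1$ mean forces $f$ to resemble a twisted character at large primes. Bazin and Klurman sharpened this as follows.

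\begin{theorem}[Bazin--Klurman \cite{BK}]\label{thm:BK}
Given $0<\delta\le1$, there is $\eps_0>0$ with the following property. If $f$ is completely multiplicative, $|f|\le1$, $\sum_{n\le x}|f(n)|^2\ge\delta x$ for large $x$, and $\mathcal N_{f,1}(x)\ll x^{\eps_0}$, then $\sum_\ell|f(\ell)-\chi(\ell)\ell^{it}|/\ell<\infty$ for some Dirichlet character $\chi$ and some $t\in\R$.
\end{theorem}

This yields a necessary condition for \eqref{eq:test} when $f$ is completely multiplicative of positive density and $p$ is close enough to $1$. We are not aware of any earlier necessary and sufficient condition for \eqref{eq:mult} or \eqref{eq:test} in the class of multiplicative functions.

\subsection{Main results}

Call $f$ \emph{thin} if $\sum_{n\le x}|f(n)|^2\ll x^{1-\delta}$ for some $\delta>0$. Our first result solves the multiplier problem for all other multiplicative functions.

\begin{theorem}\label{thm:main}
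Let $f:\N\to\C$ be multiplicative and not thin. The following are equivalent.
\begin{enumerate}
\item[(a)] $f$ is a multiplier of $L^p(\T)$ for some $p\in(1,\infty)$ with $p\ne2$.
\item[(b)] $f$ is a multiplier of $L^p(\T)$ for all $p\in(1,\infty)$.
\item[(c)] There are a Dirichlet character $\chi$ and $t\in\R$ such that
\begin{equation}\label{eq:supcond}
 \sum_\ell\ \sup_{k\ge1}\bigl|f(\ell^k)-\chi(\ell^k)\ell^{ikt}\bigr|<\infty.
\end{equation}
\end{enumerate}
\end{theorem}

For example, $\varphi(n)/n$ is a multiplier only for $p=2$. Condition \eqref{eq:supcond} has arisen before, in the work of Bazin, Pylaiev and Tyrrell \cite{BPT}, as a consequence of the boundedness of $S_f(x,\alpha)$ at one frequency. Theorem~\ref{thm:main} takes a simpler form in two cases.

\begin{corollary}\label{cor:main}
Let $1<p<\infty$ and $p\ne2$.
\begin{enumerate}
\item[(i)] A completely multiplicative function $f$ which is not thin is a multiplier of $L^p(\T)$ if and only if $|f|\le1$ and, for some $\chi$ and $t$, we have $f(\ell)=\chi(\ell)\ell^{it}$ for all but finitely many $\ell$.
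\item[(ii)] Let $A\subset\N$ have multiplicative indicator function. If $A$ contains every power of all but finitely many primes, then $L^p_A$ is complemented in $L^p(\T)$. Otherwise it can be complemented only if
\[
 \#(A\cap[1,x])\ll x^{1-|1/p-1/2|}\log x\qquad(x\ge2).
\]
\end{enumerate}
\end{corollary}

Hence the $k$-free numbers, the sums of two squares, and the integers composed of primes from a proper nonempty set of reduced residue classes all span uncomplemented subspaces. Our second result describes the functions satisfying \eqref{eq:test}. Here the answer does depend on $p$.

\begin{theorem}\label{thm:means}
Let $1<p<2$, and let $f$ be multiplicative and not thin, with $|f|\le1$. Then \eqref{eq:test} holds if and only if there are a Dirichlet character $\chi$ and $t\in\R$ such that
\begin{equation}\label{eq:pcond}
 \sum_\ell\sum_{k\ge1}\frac{|f(\ell^k)-\chi(\ell^k)\ell^{ikt}|^p}{\ell^{k(p-1)}}<\infty.
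\end{equation}
\end{theorem}

For the $k$-free numbers, \eqref{eq:pcond} reduces to $\sum_\ell\ell^{-k(p-1)}<\infty$, which is Keil's threshold. Neither theorem assumes complete multiplicativity or positive density.

We do not classify the thin multipliers. The next result shows that they must be excluded, and that the two theorems describe different classes.

\begin{proposition}\label{prop:sharp}
Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] The function $n^{-\sigma}$ is a multiplier of $L^p(\T)$ for every $\sigma>0$.
\item[(ii)] If $\sigma>|1/p-1/2|$, then so is $f(n)n^{-\sigma}$ for every bounded $f$.
\item[(iii)] Some completely multiplicative $f:\N\to\{-1,1\}$ satisfies \eqref{eq:test} for all $p>1$, but is a multiplier only for $p=2$.
\end{enumerate}
\end{proposition}

\subsection{Notations}

We write $\M_p$ for the set of multipliers of $L^p(\T)$, $T_m$ for the operator with symbol $m$, and $\|m\|_{\M_p}$ for the best constant in \eqref{eq:mult}. The divisor function is $\tau$, Dirichlet convolution is $*$, and $c_q(n)=\sum_{a\bmod q,\,(a,q)=1}e(an/q)$ is Ramanujan's sum. For $1$-bounded $f,g$ we put
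\[
 \D(f,g)^2=\sum_\ell\frac{1-\re f(\ell)\overline{g(\ell)}}{\ell}.
\]
Implied constants may depend on $p$. In Sections~\ref{sec:density}--\ref{sec:sharp} they may also depend on $f$.

\subsection{Outline of the proofs}

The sufficiency of \eqref{eq:supcond} is proved in Section~\ref{sec:local}, where each Euler factor is treated as a martingale transform. The sufficiency of \eqref{eq:pcond} is proved in Section~\ref{sec:upper}. The natural $L^2$ estimate there is false, but its restricted form holds, and that is enough to interpolate with no logarithmic loss.

For necessity, the first task is to show that a function satisfying \eqref{eq:test} is either thin or of positive upper density. We use an inequality of Elliott type whose right-hand side is a norm of the exponential sum (Proposition~\ref{prop:elliott}). A weighted $L^1$ inequality of this kind, and its iteration over scales, are due to Bazin and Klurman \cite{BK}. We apply it to an approximation of $|f|^2$. This gives a quadratic recursion for the mean square of $f$, which forces power decay once the mean square falls below a small multiple of $1/\log x$. A second recursion excludes all slower rates of decay.

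With positive density in hand, \eqref{eq:test} produces a large value of $S_f$, and we can use the following known result. It is the case $s=2$ of \cite[Theorem 2.5]{FH}, combined with \cite[Proposition 2.4]{FH}, and rests on the theorems of Hal\'asz and Daboussi.

\begin{theorem}\label{thm:uniform}
Let $f$ be multiplicative with $|f|\le1$. If $\D(f,\chi(n)n^{it})=\infty$ for every Dirichlet character $\chi$ and every $t\in\R$, then $\sup_\alpha|S_f(x,\alpha)|=o(x)$.
\end{theorem}

Another application of Proposition~\ref{prop:elliott} then gives \eqref{eq:pcond}. To reach \eqref{eq:supcond} we need test functions in many variables. As in the rotation trick of Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite{KMPT}, the Chinese remainder theorem lets us place prescribed prime powers in a finite configuration. We arrange this so that $f$ becomes a tensor product on a generalized arithmetic progression. Each prime then multiplies the norm by a definite factor.

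\section{Euler factors as multipliers}\label{sec:local}

Fix $1<p<\infty$. We use the following standard facts; see \cite{EG}. The space $\M_p$ equals $\M_{p'}$, where $1/p+1/p'=1$. It is a Banach algebra under pointwise multiplication, and $\sup|m|\le\|m\|_{\M_p}$. A pointwise limit of multipliers of norm at most $C$ has norm at most $C$. By the Marcinkiewicz multiplier theorem, $\|m\|_{\M_p}\ll1$ if $m$ is bounded and has bounded variation on each dyadic block. This applies to $n^{it}\1_{n>0}$ for fixed $t$.

\begin{lemma}\label{lem:local}
Let $\xi$ be a Dirichlet character modulo $\ell^s$, $s\ge0$, and let $(b_k)_{k\ge0}$ be bounded. Put $m(0)=0$ and $m(\ell^kn)=b_k\xi(n)$ for $\ell\nmid n$. Then $\|m\|_{\M_p}\ll\ell^s\sup_k|b_k|$.
\end{lemma}

\begin{proof}
The operators $E_ku(\alpha)=\ell^{-k}\sum_{a\bmod\ell^k}u(\alpha+a/\ell^k)$ are the conditional expectations for a decreasing sequence of $\sigma$-algebras. The symbol of $E_k$ is $\1_{\ell^k\mid n}$. Put $\Delta_k=E_k-E_{k+1}$. For a trigonometric polynomial $u$ of mean zero, Burkholder's inequality gives
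\[
 \|u\|_p\asymp\Bigl\|\Bigl(\sum_k|\Delta_ku|^2\Bigr)^{1/2}\Bigr\|_p.
\]
Write $\xi(n)=\sum_{a\bmod\ell^s}\widehat\xi(a)e(an/\ell^s)$, where $|\widehat\xi|\le1$. As $\Delta_ku$ has period $\ell^{-k}$,
\[
 |\Delta_kT_mu(\alpha)|
 =\Bigl|b_k\sum_{a\bmod\ell^s}\widehat\xi(a)\,\Delta_ku\Bigl(\alpha+\frac a{\ell^{k+s}}\Bigr)\Bigr|
 \le|b_k|\,\ell^s\,E_{k+s}|\Delta_ku|(\alpha).
\]
Stein's inequality \cite[Chapter IV, Theorem 8]{Stein} states that
\[
 \Bigl\|\Bigl(\sum_k|E_{k+s}v_k|^2\Bigr)^{1/2}\Bigr\|_p\ll\Bigl\|\Bigl(\sum_k|v_k|^2\Bigr)^{1/2}\Bigr\|_p
\]
for arbitrary $v_k$. The constants in both inequalities depend only on $p$. Taking $v_k=|\Delta_ku|$ proves the lemma.
\end{proof}

Given $\chi$ modulo $q$ and $t\in\R$, let $\psi=\psi_{\chi,t}$ be the unimodular completely multiplicative function with $\psi(\ell)=\chi(\ell)\ell^{it}$ for $\ell\nmid q$, and $\psi(\ell)=\ell^{it}$ for $\ell\mid q$.

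\begin{corollary}\label{cor:suff}
The functions $\psi$ and $\overline\psi$ lie in $\M_p$. So does every multiplicative $f$ satisfying \eqref{eq:supcond}.
\end{corollary}

\begin{proof}
Factor $\chi=\prod_{\ell\mid q}\chi_\ell$ into characters of prime power moduli. If $v_\ell$ is the $\ell$-adic valuation, then
\[
 \psi(n)=n^{it}\prod_{\ell\mid q}z_\ell^{v_\ell(n)}\chi_\ell\bigl(n\ell^{-v_\ell(n)}\bigr),
 \qquad z_\ell=\prod_{\ell'\mid q,\ \ell'\ne\ell}\overline{\chi_{\ell'}(\ell)}.
\]
So $\psi\in\M_p$ by Lemma~\ref{lem:local}, and the same holds for $\overline\psi=\psi_{\overline\chi,-t}$.

Now let $g=f\overline\psi$ and $\delta_\ell=\sup_k|g(\ell^k)-1|$. Then $\sum_\ell\delta_\ell<\infty$ by \eqref{eq:supcond}. By Lemma~\ref{lem:local} with $s=0$, the sequence $g(\ell^{v_\ell(n)})$, taken to be $1$ at $n=0$, has norm $1+O(\delta_\ell)$. The pointwise product of these sequences and $\1_{n>0}$ is $g$. Hence $g\in\M_p$, and $f=g\psi\in\M_p$.
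\end{proof}

In particular, neither \eqref{eq:mult} nor \eqref{eq:test} is affected when $f$ is multiplied by $\psi$ or $\overline\psi$.

\section{An upper bound for the means}\label{sec:upper}

The next estimate needs no multiplicativity.

\begin{proposition}\label{prop:upper}
Let $1<p<2$. For every $h:\N\to\C$ and $x\ge1$,
\[
 \mathcal N_{1*h,p}(x)^p\ll x^{p-1}\sum_{d\le x}\frac{\tau(d)|h(d)|^p}{d^{p-1}}.
\]
\end{proposition}

\begin{proof}
Let $X=2x$. Define
\[
 K_d(\alpha)=\sum_{\substack{0<|n|<X\\ d\mid n}}\Bigl(1-\frac{|n|}X\Bigr)e(n\alpha),
 \qquad
 Ub=\frac1X\sum_{d\le x}d\,b(d)K_d.
\]
Give $\N$ the measure $\nu(\{d\})=d\tau(d)$, and give $\T$ the measure $X\,d\alpha$. The function $1+K_d$ is a dilated Fej\'er kernel, so it is nonnegative with mean $1$. Thus $\int_0^1|K_d|\le2$, and $U:L^1(\nu)\to L^1(X\,d\alpha)$ has norm at most $2$.

Next suppose that $|b|\le\1_{\mathcal D}$ for a finite set $\mathcal D$. Let $N_m$ be the number of multiples of $m$ in $\mathcal D$. These multiples are distinct, so their sum is at least $mN_m^2/2$. By Parseval's identity,
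\begin{align*}
 X\int_0^1|Ub|^2\,d\alpha
 &\le\frac2X\sum_{1\le n<X}\Bigl(\sum_{d\in\mathcal D,\ d\mid n}d\Bigr)^2
 \le2\sum_{d,d'\in\mathcal D}(d,d')\\
 &=2\sum_m\varphi(m)N_m^2
 \le4\sum_m\ \sum_{d\in\mathcal D,\ m\mid d}d=4\nu(\mathcal D).
\end{align*}
So $U$ is of restricted type $(2,2)$ with an absolute constant. By the restricted form of the Marcinkiewicz interpolation theorem \cite[Chapter V, Theorem 3.15]{SW}, it is of strong type $(p,p)$, uniformly in $X$.

Take $b(d)=h(d)/d$. Then $\int_0^1|XUb|^p\,d\alpha$ satisfies the bound claimed in the proposition. Finally, $S_{1*h}(x,\cdot)$ is the image of $XUb$ under the multiplier $\1_{1\le n\le x}(1-n/X)^{-1}$, whose total variation is $O(1)$.
\end{proof}

Let $g$ be a bounded multiplicative function, and write $g=1*h$, so that $h(\ell^k)=g(\ell^k)-g(\ell^{k-1})$. The three series
\begin{equation}\label{eq:three}
 \sum_{\ell,\,k\ge1}\frac{|g(\ell^k)-1|^p}{\ell^{k(p-1)}},\qquad
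 \sum_{\ell,\,k\ge1}\frac{|h(\ell^k)|^p}{\ell^{k(p-1)}},\qquad
 \sum_{\ell,\,k\ge1}\frac{(k+1)|h(\ell^k)|^p}{\ell^{k(p-1)}}
\end{equation}
converge or diverge together. Indeed, the terms with $k>2/(p-1)$ always have a finite sum. For the other terms we use the formula for $h(\ell^k)$ in one direction, and $g(\ell^k)-1=\sum_{1\le j\le k}h(\ell^j)$ in the other.

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:means}]
Put $g=f\overline\psi$. By \eqref{eq:pcond} the series \eqref{eq:three} converge. Taking the Euler product, $\sum_d\tau(d)|h(d)|^pd^{1-p}<\infty$. Proposition~\ref{prop:upper} gives \eqref{eq:test} for $g$, and hence for $f=g\psi$.
\end{proof}

\section{An Elliott inequality in $L^p$}\label{sec:elliott}

We have $c_\ell(n)=\ell\1_{\ell\mid n}-1$. So for $p=2$ and prime moduli, the following is a form of Elliott's dual of the Tur\'an--Kubilius inequality \cite[Chapter 4]{Elliott}. For $p=1$, compare \cite[Section 5]{BK}. The proof is Gallagher's argument for the large sieve.

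\begin{proposition}\label{prop:elliott}
Let $p\ge1$, $x\ge1$ and $S(\alpha)=\sum_{n\le x}a_ne(n\alpha)$. Then
\[
 \sum_{q\le2\sqrt x}q^{1-p}\Bigl|\sum_{n\le x}a_nc_q(n)\Bigr|^p\ll x\|S\|_p^p.
\]
\end{proposition}

\begin{proof}
The inner sum equals $\sum_{(a,q)=1}S(a/q)$. By H\"older's inequality, the left-hand side is at most $\sum_\beta|S(\beta)|^p$, where $\beta$ runs over the reduced fractions in $\T$ with denominator at most $2\sqrt x$. The open arcs $I_\beta$ of length $1/(4x)$ centred at these points are disjoint, and
\[
 |S(\beta)|^p\le4x\int_{I_\beta}|S|^p+p\int_{I_\beta}|S|^{p-1}|S'|.
\]
Now sum over $\beta$. The result follows from H\"older's inequality and Bernstein's inequality $\|S'\|_p\le2\pi x\|S\|_p$.
\end{proof}

\section{Thin or of positive density}\label{sec:density}

In this section $1<p<2$, and $f$ is a $1$-bounded multiplicative function satisfying \eqref{eq:test}. Put
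\[
 F=|f|^2,\qquad M(x)=\frac1x\sum_{n\le x}F(n),\qquad c=\frac{2-p}{16}.
\]
Since $F(\ell m)=F(\ell)F(m)$ unless $\ell\mid m$, we have
\begin{equation}\label{eq:Fc}
 \frac1x\sum_{n\le x}F(n)c_\ell(n)=F(\ell)M(x/\ell)-M(x)+O(1/\ell).
\end{equation}

\begin{lemma}\label{lem:typeI}
For $y\ge2$ and $y^2\le x\le y^4$,
\[
 \sum_{y<\ell\le2y}\bigl|F(\ell)M(x/\ell)-M(x)\bigr|\ll y^{1-2c}.
\]
\end{lemma}

\begin{proof}
Write $S=S_f(x,\cdot)$, and set
\[
 \mathfrak M=\{\alpha:|S(\alpha)|>xy^{-1/4}\},\qquad
 u(n)=\int_{\mathfrak M}S(\alpha)e(-n\alpha)\,d\alpha.
\]
From \eqref{eq:test} we obtain
\begin{gather*}
 \int_{\mathfrak M}|S|\ll(xy^{-1/4})^{1-p}x^{p-1}\le y^{1/4},\\
 \sum_{n\le x}|f(n)-u(n)|^2\le\int_{\T\setminus\mathfrak M}|S|^2\ll(xy^{-1/4})^{2-p}x^{p-1}=xy^{-4c}.
\end{gather*}
By the first estimate, the numbers $|u(n)|^2$, $n\in\Z$, are the Fourier coefficients of a function of $L^1$ norm $O(y^{1/2})$. Convolving with the Dirichlet kernel, we see that $\sum_{n\le x}|u(n)|^2e(n\alpha)$ has $L^1$ norm $O(y^{1/2}\log y)$. Proposition~\ref{prop:elliott}, with exponent $1$, gives
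\[
 \sum_{y<\ell\le2y}\Bigl|\sum_{n\le x}|u(n)|^2c_\ell(n)\Bigr|\ll xy^{1/2}\log y.
\]
By the second estimate and the Cauchy--Schwarz inequality,
\[
 \sum_{n\le x}\bigl|F(n)-|u(n)|^2\bigr|\ll xy^{-2c}.
\]
Every $n\le y^4$ has at most three prime factors above $y$, so $\sum_{y<\ell\le2y}|c_\ell(n)|\ll y$. We may therefore replace $|u|^2$ by $F$ at a cost of $O(xy^{1-2c})$. The lemma follows from \eqref{eq:Fc}.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
If $f$ is not thin, then $\limsup_{x\to\infty}M(x)>0$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We first show that
\begin{equation}\label{eq:loglower}
 M(x)\gg1/\log x\qquad(x\ge2).
\end{equation}
The average of $F(\ell)$ over the primes of $(y,2y]$ is $O(M(2y)\log y)$. So for $y\ge3$, Lemma~\ref{lem:typeI} and the bound $M\le1$ give
\begin{equation}\label{eq:fill}
 M(x)\ll M(2y)\log y+y^{-c}\qquad(y^2\le x\le y^4).
\end{equation}
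When $x=2y^2$ we can do better, since then $M(x/\ell)\le2M(2y)$. For some $C\ge1$,
\[
 M(2y^2)\le CM(2y)^2\log y+Cy^{-c}.
\]
Put $B(y)=4C(\log y)\bigl(M(2y)+y^{-c/2}\bigr)$. The last inequality implies
\[
 B(y^2)\le16C^2(\log y)^2\bigl(M(2y)^2+y^{-c}\bigr)\le B(y)^2.
\]
Suppose that $B(y_0)\le1/2$ for some $y_0\ge3$, and let $y_j=y_0^{2^j}$. Then $B(y_j)\le2^{-2^j}$. By \eqref{eq:fill},
\[
 M(x)\ll2^{-2^j}\le x^{-\delta}\qquad(y_j^2\le x\le y_j^4),\qquad\delta=\frac{\log2}{4\log y_0}.
\]
These intervals cover all large $x$, so $f$ is thin, a contradiction. Thus $B(y)>1/2$ for all $y\ge3$, which proves \eqref{eq:loglower}.

\emph{Step 2.} Let $y$ be large. By the prime number theorem with the classical error term, the interval $I=(y,y+y/\log^2y]$ contains $\gg y/\log^3y$ primes. Let $\theta(y)$ be the average of $F$ over them. For $\ell\in I$ and $x\ge y^2$ we have $M(x/\ell)=M(x/y)+O(\log^{-2}y)$, because $0\le F\le1$. So Lemma~\ref{lem:typeI} and \eqref{eq:loglower} give
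\[
 \theta(y)M(x/y)=M(x)+O(\log^{-2}y)=M(x)\bigl(1+O(1/\log y)\bigr)\qquad(y^2\le x\le y^4).
\]
Taking $x=y^2,y^3,y^4$ and eliminating $\theta(y)$, we find
\[
 \frac{M(y^4)}{M(y^2)}=\Bigl(\frac{M(y^2)}{M(y)}\Bigr)^2\bigl(1+O(1/\log y)\bigr).
\]
Let $x_j=\exp(2^j)$ and $d_j=\log M(x_{j+1})-\log M(x_j)$. We have shown that $d_{j+1}=2d_j+O(2^{-j})$. Hence $d_j=2^{-k}d_{j+k}+O(2^{-j})$, uniformly in $k\ge0$. But $|d_{j+k}|\ll j+k$ by \eqref{eq:loglower}, so letting $k\to\infty$ gives $d_j\ll2^{-j}$. Therefore $\sum_jd_j$ converges, and $M(x_j)$ has a positive limit.
\end{proof}

\section{Completion of the proof of Theorem~\ref{thm:means}}\label{sec:means}

Suppose that \eqref{eq:test} holds. By Proposition~\ref{prop:dichotomy}, there are arbitrarily large $x$ for which
\[
 x\ll\int_0^1|S_f(x,\alpha)|^2\,d\alpha\ll x^{p-1}\sup_\alpha|S_f(x,\alpha)|^{2-p}.
\]
For these $x$ we have $\sup_\alpha|S_f(x,\alpha)|\gg x$. Theorem~\ref{thm:uniform} supplies $\chi$ and $t$ with $\D(f,\chi(n)n^{it})<\infty$. Put
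\[
 g(n)=f(n)\overline{\psi_{\chi,t}(n)}\,\1_{2\nmid n},\qquad g=1*h.
\]
Then $\D(g,1)<\infty$. Also $g$ satisfies \eqref{eq:test}, since $\overline\psi$ and $\1_{2\nmid n}$ are multipliers.

We use Delange's theorem \cite[Chapter III.4]{Tenenbaum}: if $G$ is multiplicative, $|G|\le1$ and $\D(G,1)<\infty$, then
\[
 \frac1x\sum_{n\le x}G(n)=\prod_{\ell'\le x}\Bigl(1-\frac1{\ell'}\Bigr)\sum_{k\ge0}\frac{G(\ell'^k)}{\ell'^k}+o(1).
\]
Let $P_\ell(x)$ denote this product for $G(n)=g(n)\1_{\ell\nmid n}$. Its factor at $2$ is $1/2$, and its other factors have modulus in $[1/3,1]$. For $\ell'\ne\ell$, the factor at $\ell'$ has real part $1-(1-\re g(\ell'))/\ell'+O(\ell'^{-2})$. Hence $|P_\ell(x)|\gg1$, uniformly in $\ell$ and $x$. Also $P_\ell(x/d)=P_\ell(x)+o(1)$ for fixed $d$.

Sorting $n$ by its $\ell$-adic valuation, we get, for fixed $\ell$ and $k\ge0$,
\[
 \frac1x\sum_{n\le x,\ \ell^k\mid n}g(n)=P_\ell(x)\sum_{j\ge k}\frac{g(\ell^j)}{\ell^j}+o(1).
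\]
For $k\ge1$ we have $c_{\ell^k}(n)=\ell^k\1_{\ell^k\mid n}-\ell^{k-1}\1_{\ell^{k-1}\mid n}$, and so
\[
 \frac1x\sum_{n\le x}g(n)c_{\ell^k}(n)=P_\ell(x)H(\ell^k)+o(1),
 \qquad H(\ell^k):=\sum_{j\ge0}\frac{h(\ell^{k+j})}{\ell^j}.
\]
Apply Proposition~\ref{prop:elliott} to $g$, keep an arbitrary finite set of prime power moduli, and let $x\to\infty$. The resulting bound does not depend on the set, so
\[
 \sum_{\ell,\,k\ge1}\frac{|H(\ell^k)|^p}{\ell^{k(p-1)}}<\infty.
\]
Now $h(\ell^k)=H(\ell^k)-H(\ell^{k+1})/\ell$ and $\ell^{-p}\ell^{-k(p-1)}\le\ell^{-(k+1)(p-1)}$. Thus the second series in \eqref{eq:three} converges, and hence so does the first. Apart from the convergent contribution of finitely many primes, the first series is \eqref{eq:pcond}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The cost of one prime}

On $L^2$, multiplying the mean of a function by a number in the unit disc cannot increase its norm. For other exponents the norm can increase to first order, in whatever direction the number moves away from $1$.

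\begin{lemma}\label{lem:oneprime}
Let $1<p<2$. There are $L\ge1$ and $\kappa>0$, depending only on $p$, with the following property. For each $z\in\C$, some nonzero trigonometric polynomial $u$ of degree at most $L$ satisfies
\[
 \|u+(z-1)\widehat u(0)\|_p^p\ge(1+\kappa|z-1|)\|u\|_p^p.
\]
\end{lemma}

\begin{proof}
The functional $J(u)=\int_0^1|u|^{p-2}\overline u$ is continuous on $L^p$, the integrand being taken as $0$ where $u=0$. By convexity,
\begin{equation}\label{eq:convex}
 \|u+w\|_p^p\ge\|u\|_p^p+p\re\bigl(wJ(u)\bigr)\qquad(w\in\C).
\end{equation}
The function equal to $-2$ on $[0,1/3)$ and to $1$ on $[1/3,1)$ has mean zero, and $J$ takes the value $(2-2^{p-1})/3>0$ on it. So one of its Fej\'er means is a real trigonometric polynomial $u_0$ with $\widehat{u_0}(0)=0$ and $J_0:=J(u_0)>0$.

Fix $\eps>0$ such that $|J(u_0+\eps\omega)-J_0|\le J_0/2$ for all $\omega\in\{\pm1,\pm i\}$. Given $z$, choose $\omega$ with $\re((z-1)\omega)\ge|z-1|/\sqrt2$, and let $u=u_0+\eps\omega$. Then
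\[
 \re\bigl((z-1)\widehat u(0)J(u)\bigr)\ge\Bigl(\frac1{\sqrt2}-\frac12\Bigr)\eps J_0|z-1|.
\]
Only four polynomials $u$ occur, so the lemma follows from \eqref{eq:convex}.
\end{proof}

\subsection{A tensor product along a progression}

\begin{proposition}\label{prop:tensor}
Let $1<p<2$, and let $g\in\M_p$ be multiplicative, with $|g|\le1$ and
\begin{equation}\label{eq:wintner}
 \sum_{\ell,\,k\ge1}\frac{|g(\ell^k)-1|}{\ell^k}<\infty.
\end{equation}
Then, with $L$ and $\kappa$ as in Lemma~\ref{lem:oneprime},
\[
 \prod_{\ell>L}\Bigl(1+\kappa\sup_{k\ge1}|g(\ell^k)-1|\Bigr)\le\|g\|_{\M_p}^p.
\]
\end{proposition}

\begin{proof}
We first recall the usual transference principle. Let $V(\theta)=\sum_av_ae(a\cdot\theta)$ be a trigonometric polynomial on $\T^r$, and let $n_0\in\Z$ and $w\in\Z^r$. Apply \eqref{eq:mult} to $\alpha\mapsto e(n_0\alpha)V(\theta+\alpha w)$, take $p$th powers and integrate over $\theta$. This gives
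\begin{equation}\label{eq:transfer}
 \Bigl\|\sum_ag(n_0+a\cdot w)v_ae(a\cdot\theta)\Bigr\|_{L^p(\T^r)}\le\|g\|_{\M_p}\|V\|_{L^p(\T^r)}.
\end{equation}

Fix distinct primes $\ell_1,\dots,\ell_r>L$ and exponents $k_1,\dots,k_r\ge1$. Put $z_j=g(\ell_j^{k_j})$ and $q_j=\ell_j^{k_j+1}$. Let $y>\max_j\ell_j$, let $W$ be the product of the remaining primes up to $y$, and put $Q=Wq_1\cdots q_r$. Choose integers $b$ and $w_1,\dots,w_r$ such that, for all $j$,
\[
 b\equiv1\ (\mathrm{mod}\ W),\quad b\equiv\ell_j^{k_j}\ (\mathrm{mod}\ q_j),\quad
 w_j\equiv1\ (\mathrm{mod}\ q_j),\quad w_j\equiv0\ (\mathrm{mod}\ Q/q_j).
\]
For $a\in\mathcal B:=\Z^r\cap[-L,L]^r$ and a large integer $m$, consider $n_a=Qm+b+a\cdot w$. If $a_j=0$ then $\ell_j^{k_j}\,\|\,n_a$. If $a_j\ne0$ then $\ell_j\nmid n_a$, because $|a_j|<\ell_j$. No other prime up to $y$ divides $n_a$. Since $|g|\le1$, it follows that
\begin{equation}\label{eq:pattern}
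 \Bigl|g(n_a)-\prod_{j:\,a_j=0}z_j\Bigr|\le\sum_{\ell>y}\ \sum_{k\ge1:\ \ell^k\mid n_a}|g(\ell^k)-1|.
\end{equation}

Average over $X<m\le2X$, with $X$ a large integer. A prime power $\ell^k$ with $\ell>y$ divides $n_a$ for at most $X/\ell^k+1$ values of $m$. Only the $o(X)$ prime powers up to $3QX$ can occur. Hence the right-hand side of \eqref{eq:pattern} has average at most $\eta(y)+o(1)$, where $\eta(y)$ is the part of \eqref{eq:wintner} with $\ell>y$. We can therefore choose $m$ so that the left-hand side of \eqref{eq:pattern} is at most $|\mathcal B|\eta(y)+1/y$ for all $a\in\mathcal B$ simultaneously.

Let $u_j$ be the polynomial given by Lemma~\ref{lem:oneprime} for $z_j$. Apply \eqref{eq:transfer} with $V(\theta)=\prod_ju_j(\theta_j)$ and $n_0=Qm+b$, and let $y\to\infty$. The coefficients on the left converge to those of a product, and we obtain
\[
 \prod_{j\le r}\|u_j+(z_j-1)\widehat{u_j}(0)\|_p\le\|g\|_{\M_p}\prod_{j\le r}\|u_j\|_p.
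\]
So $\prod_j(1+\kappa|z_j-1|)\le\|g\|_{\M_p}^p$. The primes and the exponents were arbitrary, and the proposition follows.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Corollary~\ref{cor:suff} shows that (c) implies (b), and clearly (b) implies (a). Assume (a). By duality we may take $1<p<2$.

We first reduce to the case $|f|\le1$. Let $B_\ell=\sup_{k\ge0}|f(\ell^k)|\ge1$. Then $\prod_\ell B_\ell=\sup|f|<\infty$, so $\sum_\ell(B_\ell-1)<\infty$. Define a multiplicative function $\rho$ by $\rho(\ell^k)=1/\max(1,|f(\ell^k)|)$. It lies in $\M_p$ by Corollary~\ref{cor:suff}, and it is bounded below by a positive constant. So $f\rho$ is a $1$-bounded multiplier which is not thin. Moreover $|f(\ell^k)-(f\rho)(\ell^k)|\le B_\ell-1$, so \eqref{eq:supcond} for $f\rho$ implies \eqref{eq:supcond} for $f$.

Now let $|f|\le1$. Since $f$ satisfies \eqref{eq:test}, Theorem~\ref{thm:means} gives $\chi$ and $t$ for which \eqref{eq:pcond} holds. The function $g=f\overline{\psi_{\chi,t}}$ belongs to $\M_p$. By H\"older's inequality, and because $p'>p$,
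\[
 \sum_\ell\frac{|g(\ell)-1|}{\ell}
 \le\Bigl(\sum_\ell\frac{|g(\ell)-1|^p}{\ell^{p-1}}\Bigr)^{1/p}\Bigl(\sum_\ell\ell^{-p'/p}\Bigr)^{1/p'}<\infty.
\]
The terms of \eqref{eq:wintner} with $k\ge2$ trivially have a finite sum. Proposition~\ref{prop:tensor} now gives $\sum_\ell\sup_k|g(\ell^k)-1|<\infty$, which implies \eqref{eq:supcond}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) A bounded completely multiplicative function is $1$-bounded. If $|z|\le1$ and $z\ne1$, then the Ces\`aro means of $z^k$ tend to $0$, so $\sup_k|z^k-1|\ge1$. Apply this with $z=f(\ell)\overline{\chi(\ell)}\ell^{-it}$. It shows that, for $|f|\le1$, condition \eqref{eq:supcond} holds exactly when $f(\ell)=\chi(\ell)\ell^{it}$ for all but finitely many $\ell$.

(ii) The first assertion follows from Corollary~\ref{cor:suff}. For the second, we may assume that $p<2$ and $\1_A\in\M_p$. Infinitely many primes have a power outside $A$, so \eqref{eq:supcond} fails for every $\chi$ and $t$. Hence $\1_A$ is thin. For large $x$, there are therefore $\gg\sqrt x/\log x$ primes in $(\sqrt x,2\sqrt x]$ outside $A$. For each of them, \eqref{eq:Fc} with $F=\1_A$ reads
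\[
 \frac1x\sum_{n\le x}\1_A(n)c_\ell(n)=-M(x)+O(x^{-1/2}).
\]
If $M(x)\ll x^{-1/2}$ there is nothing to prove. Otherwise Proposition~\ref{prop:elliott} and \eqref{eq:test} give $x^{1-p/2}M(x)^p\ll\log x$, as required.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Part (i) holds because $n^{-\sigma}\1_{n>0}$ has bounded variation.

For (ii), we may take $p\le2$. Restrict $f(n)n^{-\sigma}$ to $N\le n<2N$. This piece has multiplier norm $O(N^{-\sigma})$ on $L^2$. By the Cauchy--Schwarz inequality, its kernel has $L^1$ norm $O(N^{1/2-\sigma})$. By the Riesz--Thorin theorem, its norm on $L^p$ is $O(N^{1/p-1/2-\sigma})$, which is summable over $N=2^j$.

For (iii), choose distinct primes $\ell_j>2^j$, $j\ge1$. Put $f(\ell_j)=-1$, and $f(\ell)=1$ at all other primes. Then \eqref{eq:pcond} holds with $\chi=1$ and $t=0$ for every $1<p<2$, so \eqref{eq:test} holds in that range. For $p\ge2$, it follows from Parseval's identity and the bound $|S_f|\le x$.

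Suppose that $f(\ell)=\chi(\ell)\ell^{it}$ for all large $\ell$. Since $\D(f,1)<\infty$, we get $\D(1,\chi(n)n^{it})<\infty$. This forces $\chi$ to be principal and $t=0$, contradicting $f(\ell_j)=-1$. By Corollary~\ref{cor:main}(i), $f$ is not a multiplier for any $p\ne2$.
\end{proof}

The thin sets remain a separate problem. For instance, Rudin's conjecture that the squares form a $\Lambda(r)$ set for all $r<4$ would make their span complemented for $4/3<p<4$. A $\Lambda(r)$ set with $r>2$ has $O(x^{2/r})$ elements up to $x$. We do not know whether the exponent $1-|1/p-1/2|$ in Corollary~\ref{cor:main}(ii) can be lowered to the corresponding value $1-2|1/p-1/2|$.

\end{document}
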